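\documentclass[10pt]{llncs}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\zo}{\{0,1\}}
\newcommand{\zon}{\{0,1\}^n}
\newcommand{\dep}{{\rm dep}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\prob}{{\rm Prob}}
\newcommand{\Ex}{{\mathbb E}}
\newcommand{\polylog}{\,{\rm polylog}\,}
\newcommand{\cS}{{\cal S}}

\title{Kolmogorov complexity extraction from dependent strings in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\pagestyle{plain}
\maketitle

\begin{abstract}
Zimand showed that from two $n$-bit strings with Kolmogorov complexity $s$ and dependency $\alpha$ one can compute about $s$ bits whose randomness deficiency is $\alpha+O(1)$, even given one of the inputs, and that this is essentially optimal. His extractor searches through tables of exponential size. We give a polynomial-time extractor with nearly the same parameters, for every $s\ge\polylog n$ and every $\alpha\le s/\polylog n$. It outputs $s-(\alpha+1)\polylog n$ bits with deficiency $(1+o(1))\alpha+O(1)$. For small $s$, earlier polynomial-time constructions tolerated only dependency $s^c$, with a small constant $c>0$. For distributions, we obtain explicit two-source condensers with small entropy gap, and explicit three-source extractors, with error $2^{-k/\polylog n}$ for every min-entropy $k\ge \polylog n$. The main tool is a correlation breaker that spends only $\polylog n$ bits of entropy per row, however many rows are correlated and however small the error is. Its analysis uses Kolmogorov complexity.
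\end{abstract}

\section{Introduction}

A Kolmogorov extractor turns partially random strings into a string that is almost incompressible. One input is not enough for this task~\cite{VV}. Two inputs are enough, provided that they do not share too much information. The shared information is measured by the dependency $\dep(x,y)=\max\{C(x)-C(x\mid y),\,C(y)-C(y\mid x)\}$, and the quality of an output $z$ by its randomness deficiency $|z|-C(z)$.

Zimand~\cite{Zim} determined what computable functions can do in this setting. Let the inputs have length $n$, complexity at least $s$ and dependency at most $\alpha$. No computable function guarantees a deficiency below $\alpha-O(\log n)$. On the other hand, if $\alpha\le s-7\log n-O(1)$, some computable function outputs $s-7\log n$ bits with deficiency $\alpha+O(1)$, even conditioned on either input. That function looks up its value in a $2^n$-by-$2^n$ balanced table found by exhaustive search. This leaves the question of how much of the theorem holds in polynomial time (see also the survey~\cite{ZimS}).

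By the work of Fortnow et al.~\cite{FHPVW} and Hitchcock et al.~\cite{HPV}, this is a question about the error of explicit two-source condensers. Roughly, complexity $s$ corresponds to min-entropy $s$, and tolerating dependency $\alpha$ corresponds to error $2^{-\alpha}$. For linear min-entropy, Rao~\cite{Rao} built condensers with exponentially small error. Recently Li~\cite{Li26} and Lewko~\cite{Lew} built extractors with such error, which handles $s=\delta n$ and $\alpha\le b_\delta n$ for every constant $\delta>0$. Doron and Goodman (as reported in~\cite{Li26}) reach min-entropy $k\ge n^{1-c}$ with error $2^{-k^c}$. For low min-entropy, the extractor of Chattopadhyay and Zuckerman~\cite{CZ} has polynomially small error, which allows $\alpha=O(\log n)$. The work closest to ours is the condenser of Ben-Aroya, Cohen, Doron and Ta-Shma~\cite{BCDT}. It has error $\epsilon$ and entropy gap $o(\log(1/\epsilon))$ for min-entropy $\polylog(n/\epsilon)$, so it allows $\alpha\le s^c$ for a small constant $c$. Even with three sources, the best error we know of for low min-entropy $k$ is Li's $2^{-k^c}$~\cite{Li15}.

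We show that polynomial time suffices in the whole range of dependencies, up to a polylogarithmic factor.
\smallskip

\emph{Result 1} (informal statement; see Theorem~\ref{t:kolm}). For every $s\ge\polylog n$ and $\alpha\le s/\polylog n$, there is a polynomial-time Kolmogorov extractor that outputs $s-(\alpha+1)\polylog n$ bits with deficiency $(1+o(1))\alpha+O(1)$, conditioned on either input. If $\alpha\le s^{1/3}/\polylog n$, one can output $(1-o(1))s$ bits with deficiency $\alpha+O(1)$.
\smallskip

The main technical result is an explicit balanced table, to take the place of the one found by search.
\smallskip

\emph{Result 2} (informal statement; see Theorem~\ref{t:table}). For every $d$, one can color the $2^n$-by-$2^n$ table with $2^d$ colors in polynomial time so that no color occupies more than a $2^{-(1-o(1))d}$ fraction of any $2^k$-by-$2^k$ rectangle, where $k=d\polylog n$.
\smallskip

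A random table needs $k\approx d+\log n$. The same table gives error exponents that are optimal up to a polylogarithmic factor in the setting of distributions.
\smallskip

\emph{Result 3} (informal statement; see Theorem~\ref{t:dist}). For every $\epsilon\le1/2$ and every min-entropy $k\ge\log(1/\epsilon)\polylog n$, there are an explicit two-source condenser with error $\epsilon$ and entropy gap $o(\log(1/\epsilon))$, and an explicit three-source extractor with error $\epsilon$.
\smallskip

Some cases remain open. We do not treat dependencies between $s/\polylog n$ and $s$, and for $\alpha$ above $s^{1/3}/\polylog n$ our deficiency exceeds the optimum by $o(\alpha)$. For linear $s$, the results of~\cite{Li26} are stronger than ours. Our condenser is not a two-source extractor with negligible error.
\smallskip

{\it Discussion of some technical aspects.} We follow the plan of~\cite{Li13,CZ}: compute polynomially many bits with some form of bounded independence, and let them vote. The vote is by majority, as in Viola's work~\cite{Vio}. For error $\epsilon$ one has to control products of $r\ge\log(1/\epsilon)$ votes with accuracy $n^{-\Omega(r)}$. The usual tool is a correlation breaker with advice~\cite{Coh,CGL}, built from alternating extraction~\cite{DP}. It makes one vote independent of $r$ others. Each of its messages must be as long as the logarithm of the inverse accuracy, and the sources pay for $r$ such messages. So the cost in entropy is at least quadratic in $r$.

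Our messages have polylogarithmic length whatever $r$ is. No single vote is then reliable to the accuracy we need, and we show instead that many votes are reliable \emph{jointly}. Kolmogorov complexity suits this argument, because an unlikely failure becomes a quantity of mutual information, and such quantities add up by the chain rule. This supports the suggestion in~\cite{Zim} that Kolmogorov complexity can help in the analysis of multi-source extractors.

Several other ingredients are borrowed. Taking parities along a sampler to make bad votes rare is from~\cite{BDT}. Exchanging two roles for each bit of advice is the flip-flop idea of~\cite{Coh}. The way we set aside spoiled coordinates resembles the restoration of density in lifting theorems~\cite{GLMWZ}. The output is lengthened by Shaltiel's method~\cite{Sha}, and the final passage from tables to strings is the argument of~\cite{Zim}.

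\section{Preliminaries}

Logarithms are to base $2$, $[n]=\{1,\ldots,n\}$, and $n$ is always sufficiently large. $C(u\mid\omega)$ is the plain Kolmogorov complexity of $u$ given $\omega$ (see~\cite{LV}), and
\[
I(u:v\mid\omega)=C(u\mid\omega)-C(u\mid v,\omega).
\]
The strings whose complexity we measure have length $n^{O(1)}$, while conditions may be longer. By the Symmetry of Information Theorem, the following hold within $O(\log n)$: $I$ is symmetric and nonnegative, and
\begin{align*}
C(u,v\mid\omega)&=C(u\mid\omega)+C(v\mid u,\omega),\\
I((u,u'):v\mid\omega)&=I(u:v\mid\omega)+I(u':v\mid u,\omega).
\end{align*}
We call these identities the chain rule. If $u$ lies in a set of size at most $2^b$ that can be enumerated from $\omega$ and $O(\log n)$ more bits, then $C(u\mid\omega)\le b+O(\log n)$.

\subsection{Limited independence}

Communication between the holders of $x$ and $y$ cannot create dependency. The next lemma is a standard form of this fact (compare~\cite{RZ}).

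\begin{lemma}\label{l:talk}
If $C(M\mid x,\omega)\le b$, then
\[
I(x:y\mid\omega)-I(x:y\mid\omega,M)=I(M:y\mid\omega)\pm O(b+\log n).
\]
\end{lemma}
\begin{proof}
Expand $I((x,M):y\mid\omega)$ by the chain rule in both orders, and note that $I(M:y\mid x,\omega)\le b$.\qed
\end{proof}

\subsection{Seeded extractors}

An $(n,k)$-source is a distribution on $\zon$ that gives each string probability at most $2^{-k}$. We take $k$ to be an integer, so every such source is a mixture of uniform distributions on sets of size $2^k$~\cite{CG}. A function $\Ext:\zon\times\zo^d\to\zo^m$ is a \emph{strong $(k,\epsilon)$-extractor} if, for every $(n,k)$-source $X$, the statistical distance of $\Ext(X,\sigma)$ from uniform is at most $\epsilon$ on average over the seeds $\sigma$. In that case, for every $T\subseteq\zo^m$,
\begin{equation}\label{e:sampler}
\bigl|\{x \mid \prob_\sigma[\Ext(x,\sigma)\in T]>|T|/2^m+\epsilon\}\bigr|<2^k .
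\end{equation}

\begin{theorem}[\cite{GUV}]\label{t:guv}
There is a constant $c_0\ge1$ such that, whenever $\epsilon\le1/2$ and $2m+c_0\log(n/\epsilon)\le k\le n$, there is a polynomial-time strong $(k,\epsilon)$-extractor with output length $m$ and seed length at most $c_0\log(n/\epsilon)$.
\end{theorem}

A seed can be lengthened by ignoring bits. We also use the standard iterated form of Theorem~\ref{t:guv}~\cite{WZ}. Applying it $O(\log n)$ times with independent seeds and error $\epsilon/n$, each time extracting a third of the remaining entropy, gives a strong $(k,\epsilon)$-extractor with
\begin{equation}\label{e:iter}
m=k-O(\log(n/\epsilon)),\qquad d=O(\log^2 n\cdot\log(1/\epsilon)).
\end{equation}

For $\ell\ge\log^2n$ put $\lambda(\ell)=\lfloor \ell/(8c_0)\rfloor$. When $2\ell'+\ell\le n$, Theorem~\ref{t:guv} gives a strong $(2\ell'+\ell,\,2^{-4\lambda(\ell)})$-extractor $\Ext_{\ell,\ell'}$ with seed length $\ell$ and output length $\ell'$. The following lemma describes its behavior on individual strings.

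\begin{lemma}\label{l:one}
Let $y\in\zon$ and $\sigma\in\zo^\ell$. If $C(y\mid\omega)\ge2\ell'+\ell$ and $C(\sigma\mid y,\omega)\ge\ell-\lambda(\ell)$, then
\[
C(\sigma,\Ext_{\ell,\ell'}(y,\sigma)\mid\omega)\ge C(\sigma\mid y,\omega)+\ell'-O(\log n).
\]
\end{lemma}
\begin{proof}
Write $\Ext=\Ext_{\ell,\ell'}$, $\lambda=\lambda(\ell)$, $\kappa=C(y\mid\omega)$, and
$\Delta=\ell'-C(\Ext(y,\sigma)\mid\sigma,\omega)$. By the chain rule it is enough to show that $\Delta\le I(\sigma:y\mid\omega)+O(\log n)$.

Let $Y_0=\{y'\in\zon\mid C(y'\mid\omega)\le\kappa\}$, and choose $Y_1\supseteq Y_0$ with $2^{2\ell'+\ell}\le|Y_1|\le2^{\kappa+1}$. For a seed $\sigma'$, let $T_{\sigma'}=\{z\in\zo^{\ell'}\mid C(z\mid\sigma',\omega)\le\ell'-\Delta\}$. This set has density less than $2^{1-\Delta}$. Call $\sigma'$ \emph{heavy} if more than $2^{\kappa+1}(2^{1-\Delta}+2^{-2\lambda})$ strings $y'\in Y_0$ have $\Ext(y',\sigma')\in T_{\sigma'}$.

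With a heavy seed, the output on a uniform element of $Y_1$ is more than $2^{-2\lambda}$ away from uniform. By Markov's inequality, at most a $2^{-2\lambda}$ fraction of the seeds are heavy. They can be enumerated from $\omega$ and $O(\log n)$ bits, so they have complexity at most $\ell-2\lambda+O(\log n)$ given $\omega$. Hence $\sigma$ is not heavy.

Since $y\in Y_0$ and $\Ext(y,\sigma)\in T_\sigma$, we get $C(y\mid\sigma,\omega)\le\kappa-\min\{\Delta,2\lambda\}+O(\log n)$. Thus $\min\{\Delta,2\lambda\}\le I(\sigma:y\mid\omega)+O(\log n)$. By hypothesis the right side is at most $\lambda+O(\log n)<2\lambda$, so the minimum is $\Delta$.\qed
\end{proof}

\section{Balanced tables in polynomial time}

\begin{theorem}\label{t:table}
There are a constant $c_1$ and a polynomial-time function $W:\zon\times\zon\to\zon$ with the following property. Let $W_d$ denote its first $d$ bits, let $0<\eta\le1$, and let $k\ge d\,\eta^{-2}\log^{c_1}n$. Then for all $A,B\subseteq\zon$ of size at least $2^k$ and all $z\in\zo^d$,
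\[
\prob_{x\in A,\,y\in B}[W_d(x,y)=z]\le\Bigl(\frac{1+\eta}{2}\Bigr)^{d}.
\]
\end{theorem}

\subsection{Proof overview}

Each bit of $W$ is the majority of $L=n^{O(1)}$ signs, which belong to objects that we call \emph{rows}. The sign of a row is the product of a few signs, each computed by a short conversation between Alice, who holds $x$, and Bob, who holds $y$. We call these conversations \emph{threads}. In a thread, every message is the seed with which the other party extracts the next message.

The event that $d$ majorities take given values is bounded above by a low-degree polynomial in the signs. In this polynomial, a product of $r$ signs has a coefficient of about $L^{-r/2}$ times the constant term. So it suffices to prove that the biases of all products of $r$ signs add up to much less than $L^{r/2}$.

Some products are biased, since $A$ may force the opening messages of certain rows to be constant. We isolate a class of \emph{fragile} sets of rows and count them. Every other product must have a bias that is exponentially small in $r$. We may therefore ignore the pairs $(x,y)$ with mutual information above $O(r\log n)$, but not the others.

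This much dependency can spoil many threads, because threads with equal messages are spoiled together. We set aside a small set $K$ of threads that absorbs the dependency. Given $K$, no group of other threads leaks much information per thread. If the set of rows is not fragile, many threads still have an opening message that is random given $K$.

These threads are random only one at a time, and they may all be equal. We separate them using their names, one bit at a time. Threads with bit $1$ send a long message while threads with bit $0$ send a short one, and then the roles are exchanged. The short messages reveal little about the long ones \emph{on average}, so only a small fraction of the threads is lost at each step. At the end the surviving threads are jointly random, and an inner product turns this into a bound on the bias.

\subsection{Construction of the table}

Let $\nu=\lceil c_0\log(8n)\rceil$, $Q=2^\nu$ and $L=Q^{60}-1$. Identify $[L]$ with the nonzero strings of length $60\nu$. Theorem~\ref{t:guv} gives a $(3\nu,1/4)$-extractor
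\[
\Gamma:\zo^{60\nu}\times[w]\to\zo^\nu ,
\]
whose number of seeds is $w=(\log n)^{O(1)}$. Put
\[
R=w\lceil\log n\rceil^4 .
\]
A message is \emph{short} if it has length $R^2$, and \emph{long} if it has length $R^3$. Let $F:\zon\times\zo^\nu\to\zo^{R^3}$ be a $(3R^3,1/8)$-extractor from Theorem~\ref{t:guv}.

A \emph{row} is a pair $(b,i)\in[n]\times[L]$. It contains the $w$ \emph{threads} $u=(b,i,j)$, $j\in[w]$. There are at most $Q^{61}$ rows and $Q^{62}$ threads. Give the threads distinct \emph{names} of $a=62\nu$ bits, and put $H=2a+2$.

Thread $u=(b,i,j)$ consists of messages $M_u^0,\ldots,M_u^H$. Alice speaks at even times and Bob at odd times.
\begin{enumerate}
\item The opening message is $M_u^0=F(x,\Gamma(i,j))$.
\item For $h\ge1$, the speaker obtains $M_u^h$ by applying $\Ext_{\ell,\ell'}$ to his or her own input with the seed $M_u^{h-1}$. Here $\ell=|M_u^{h-1}|$, and $\ell'$ is chosen as follows. For $p\in[a]$, if the $p$-th bit of the name of $u$ is $1$, then $M_u^{2p-1}$ is long and $M_u^{2p}$ is short. If that bit is $0$, then $M_u^{2p-1}$ is short and $M_u^{2p}$ is long. The messages $M_u^{H-1}$ and $M_u^H$ are short.
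\item Finally the parties compute, but do not send, the long strings
\[
U_u=\Ext_{R^2,R^3}(x,M_u^{H-1}),\qquad V_u=\Ext_{R^2,R^3}(y,M_u^{H}).
\]
\end{enumerate}
The sign of a row is
\[
Z_{b,i}=(-1)^{\sum_{u}\langle U_u,V_u\rangle},
\]
where the sum is over its threads. The $b$-th bit of $W(x,y)$ is $1$ if $\sum_iZ_{b,i}>0$, and is $0$ otherwise. Clearly $W$ is computable in polynomial time.

For a set $\cS$ of rows, let $Z_\cS$ be the product of their signs. The core of the proof is the following estimate.

\begin{proposition}\label{p:bias}
Let $|A|,|B|\ge2^k$ and $1\le r\le k/R^5$. For $(x,y)$ uniform in $A\times B$,
\[
\sum_{|\cS|=r}\bigl|\Ex\, Z_\cS\bigr|\le Q^{18r}.
\]
\end{proposition}

We prove it in Sections~\ref{s:fragile}--\ref{s:bias}. There $A$, $B$ and $r$ are fixed, and \emph{all complexities are also conditioned on $n$, $A$ and $B$}. The constants in $O(\cdot)$ depend only on the universal machine and on the algorithm of Theorem~\ref{t:guv}.

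For a set $G$ of threads, $M_G^h$ is the list of the pairs $(u,M_u^h)$ with $u\in G$, and $\|M_G^h\|$ is the total length of these messages. The lists $U_G$ and $V_G$ are defined in the same way. Specifying $G$, or splitting its entries off a larger list, costs $O(|G|\log n)$ bits. We use this without further comment.

\subsection{Fragile sets of rows}\label{s:fragile}

Call $(x,y)\in A\times B$ \emph{typical} if $C(x,y)\ge\log|A|+\log|B|-62r\nu$. A random pair fails to be typical with probability at most $2Q^{-62r}$. Since $C(x)\le\log|A|+O(1)$ and $C(y)\le\log|B|+O(1)$, a typical pair satisfies
\begin{equation}\label{e:typ}
I(x:y)=O(r\log n),\qquad C(x)\ge0.9k,\qquad C(y)\ge0.9k .
\end{equation}
All the strings computed by the threads of $r$ rows, together with their names, take $O(rwR^3\log n)=o(k)$ bits. Conditioned on any of them, $x$ and $y$ therefore keep complexity at least $k/2\ge3R^3$. This is the first hypothesis of Lemma~\ref{l:one} in every use that we make of it.

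\begin{definition}
A thread $u$ is \emph{fresh} for $x$ and a set $K$ of threads if $C(M_u^0\mid M_K^0)\ge R^3-3$. A set $\cS$ of $r$ rows is \emph{fragile} for $x$ if there is a set $K$ of at most $r/10$ threads such that at most $r/10$ rows of $\cS$ contain a thread that is fresh for $x$ and $K$.
\end{definition}

Note that threads in $K$ are not fresh.

\begin{lemma}\label{l:fragile}
If $C(x)\ge0.9k$, then at most $Q^{17r}$ sets of $r$ rows are fragile for $x$.
\end{lemma}
\begin{proof}
Fix $K$ with $|K|\le r/10$. The set $T=\{z\in\zo^{R^3}\mid C(z\mid M_K^0)<R^3-3\}$ has density less than $1/8$. By~\eqref{e:sampler}, fewer than $2^{3R^3}$ strings are mapped into $T$ by more than a quarter of the seeds of $F$. These strings can be enumerated from $M_K^0$. Since $C(x\mid M_K^0)\ge k/2$, the string $x$ is not among them.

So at most a quarter of the seeds $\sigma$ have $F(x,\sigma)\in T$. Applying~\eqref{e:sampler} to $\Gamma$, fewer than $Q^3$ indices $i$ have all their seeds $\Gamma(i,j)$ of this kind. Hence at most $Q^4$ rows have no fresh thread.

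A fragile set is specified by $K$, by its rows without a fresh thread, and by at most $r/10$ other rows. The number of choices is at most
\[
(Q^{62}+1)^{r/10}\,(Q^4+1)^r\,(Q^{61}+1)^{r/10}\le Q^{17r}.
\]
\qed
\end{proof}

\subsection{Setting aside the dependency}\label{s:leak}

Fix a set $\cS$ of $r$ rows, and let $S$ be the set of its $rw$ threads. Let
\[
\tau_h=(S,M_S^0,\ldots,M_S^{h-1})
\]
be the history before time $h$, and let $\tau=\tau_{H+1}$ be the whole \emph{record}. Let $z_h$ be the input of the party who \emph{receives} the messages of time $h$. Thus $z_h=y$ for even $h$, and $z_h=x$ for odd $h$. The list $M_S^h$ is computable from $\tau_h$ and $z_{h+1}$.

For $K\subseteq S$ and a nonempty $G\subseteq S\setminus K$, the \emph{leaks} of $G$ given $K$ are the numbers
\begin{align}
&I(M_G^0:S\mid M_K^0),\tag{L0}\\
&I(M_G^h:z_h\mid\tau_h,M_K^h) &&(0\le h\le H),\tag{L1}\\
&I(M_G^{h+1}:z_{h+1}\mid\tau_h,M_{K\cup G}^h,M_K^{h+1}) &&(0\le h<H).\tag{L2}
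\end{align}
There are $O(\log n)$ kinds of leak, a kind being a formula together with a value of $h$.

For any pair $(x,y)\in A\times B$, consider the following process. Start with $K=\emptyset$. While some leak of some $G$ given $K$ exceeds $R|G|$, take the first such pair (kind, $G$) in a fixed order, and add $G$ to $K$. The sequence of pairs taken is the \emph{run} of $(x,y)$. From now on $K$ denotes the final set. By construction,
\begin{equation}\label{e:closed}
\text{every leak of every nonempty $G\subseteq S\setminus K$ given $K$ is at most $R|G|$.}
\end{equation}

\begin{lemma}\label{l:K}
If $(x,y)$ is typical, then $|K|\le r/10$.
\end{lemma}
\begin{proof}
Write $\Phi(\omega)=I(x:y\mid\omega)$. By~\eqref{e:typ} and Lemma~\ref{l:talk}, $\Phi(\tau_0)=O(|S|\log n)$ and $\Phi(\tau_{h+1})\le\Phi(\tau_h)+O(\log n)$. So $\Phi(\tau_h)=O(|S|\log^2n)$ for all $h$.

Let $G_1,G_2,\ldots$ be the sets added, and let $K_j=G_1\cup\cdots\cup G_j$. Fix a kind of leak, and sum over all $j$ the leak of $G_j$ given $K_{j-1}$.

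For (L0), the chain rule bounds the sum by $I(M_K^0:S)+O(|S|\log n)=O(|S|\log n)$. For (L1), put $\omega_j=(\tau_h,M_{K_j}^h)$. By Lemma~\ref{l:talk}, the $j$-th term is at most
\[
\Phi(\omega_{j-1})-\Phi(\omega_j)+O(|G_j|\log n).
\]
For (L2) the same bound holds with $\omega_j=(\tau_h,M_{K_j}^h,M_{K_j}^{h+1})$, by applying Lemma~\ref{l:talk} first to $M_{G_j}^h$ and then to $M_{G_j}^{h+1}$. In both cases the sum telescopes, and it is at most $\Phi(\tau_h)+O(|S|\log n)$.

The total over all kinds is thus $O(|S|\log^3n)$. Every leak is at least $-O(\log n)$, and at step $j$ one of them exceeds $R|G_j|$. Hence $R|K|=O(|S|\log^3n)=O(rR/\log n)$.\qed
\end{proof}

\subsection{Separating the threads}\label{s:separate}

In this subsection $(x,y)$ is typical. For disjoint $P,T\subseteq S\setminus K$, let
\[
D_h(P\mid T)=\|M_P^h\|-C(M_P^h\mid\tau_h,M_{T\cup K}^h,z_h).
\]
This is the deficiency of the messages of $P$ as seen by their receiver, who is also shown the simultaneous messages of $T$ and $K$. The next lemma says that one step of extraction resets this deficiency, at the price of losing some threads of $P$. Nothing is assumed about the threads of $T$.

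\begin{lemma}\label{l:step}
Let $P,T\subseteq S\setminus K$ be disjoint, and let $g\ge|P|+|T|$. Suppose that $D_h(P\mid T)\le\delta$, where $\delta\ge Rg$, and that all messages in $M_P^h$ have length at least $\ell\in\{R^2,R^3\}$. Let $N_u$ stand for $M_u^{h+1}$ (if $h<H$), or for $U_u$ (if $h=H-1$), or for $V_u$ (if $h=H$). Then there is $P'\subseteq P$ with $|P\setminus P'|=O(\delta/\ell)$ and
\begin{equation}\label{e:step}
C(N_{P'}\mid\tau_h,M_{P\cup T\cup K}^h,N_{T\cup K})\ge\|N_{P'}\|-2Rg .
\end{equation}
In the case $N_u=M_u^{h+1}$, also $D_{h+1}(P'\mid T)\le4Rg$.
\end{lemma}
\begin{proof}
We may assume $P\ne\emptyset$. Put $G=P\cup T$ and $z=z_h$. In all three cases, $N_u$ is extracted from $z$ with the seed $M_u^h$. Let $u_1,u_2,\ldots$ be the threads of $P$, and let $\sigma_j=M_{u_j}^h$. Put
\[
\omega_1=\omega=(\tau_h,M_{T\cup K}^h,N_{T\cup K}).
\]
Go through the threads in order, and \emph{keep} $u_j$ if $C(\sigma_j\mid z,\omega_j)\ge|\sigma_j|-\lambda(|\sigma_j|)$. Form $\omega_{j+1}$ by appending $u_j$ and $\sigma_j$ to $\omega_j$, and also $N_{u_j}$ if $u_j$ is kept. Let $P'$ be the set of kept threads.

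Given $z$, the string $\omega$ is computable from $\tau_h$ and $M_{T\cup K}^h$. Likewise, $\omega_{j+1}$ is computable from $z$, $\omega_j$, $\sigma_j$ and $O(\log n)$ bits. Concatenating descriptions of the $\sigma_j$ gives
\begin{equation}\label{e:concat}
\|M_P^h\|-\delta-O(\log n)\le C(M_P^h\mid z,\omega)\le\sum_jC(\sigma_j\mid z,\omega_j)+O(g\log n).
\end{equation}
Each term of the sum is at most $|\sigma_j|+O(1)$, and it is below $|\sigma_j|-\lambda(\ell)$ if $u_j$ is not kept. Hence $|P\setminus P'|=O(\delta/\ell)$.

If $u_j$ is kept, Lemma~\ref{l:one} gives
\[
C(\sigma_j,N_{u_j}\mid\omega_j)\ge C(\sigma_j\mid z,\omega_j)+|N_{u_j}|-O(\log n).
\]
If it is not kept, we use $C(\sigma_j\mid\omega_j)\ge C(\sigma_j\mid z,\omega_j)-O(1)$. Summing over $j$, the chain rule and~\eqref{e:concat} give
\[
C(M_P^h,N_{P'}\mid\omega)\ge C(M_P^h\mid z,\omega)+\|N_{P'}\|-O(g\log n).
\]
Subtracting $C(M_P^h\mid\omega)$, we obtain
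\[
C(N_{P'}\mid M_P^h,\omega)\ge\|N_{P'}\|-I(M_P^h:z\mid\omega)-O(g\log n).
\]
Since $N_{T\cup K}$ is computable from $z$ and the rest of $\omega$,
\begin{align*}
I(M_P^h:z\mid\omega)&\le I(M_P^h:z\mid\tau_h,M_{T\cup K}^h)+O(\log n)\\
&\le I(M_G^h:z\mid\tau_h,M_K^h)+O(g\log n),
\end{align*}
where the second step is the chain rule. The last mutual information is the leak (L1), which is at most $Rg$ by~\eqref{e:closed}. This proves~\eqref{e:step}.

Now let $N_u=M_u^{h+1}$. Adding $z_{h+1}$ to the condition in~\eqref{e:step} lowers the left side by
\[
I(N_{P'}:z_{h+1}\mid\tau_h,M_{G\cup K}^h,N_{T\cup K}).
\]
By the chain rule, this is at most the leak (L2) of $G$ plus $O(g\log n)$, and so at most $2Rg$. Finally, $\tau_{h+1}$ is computable from $\tau_h$ and $z_{h+1}$. Allowing $O(\log n)$ bits for this, which the slack in the last bound covers, we get $D_{h+1}(P'\mid T)\le4Rg$.\qed
\end{proof}

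Let $J\subseteq S\setminus K$ be the set of threads of $S$ that are fresh for $x$ and $K$.

\begin{lemma}\label{l:induct}
There is a constant $c$ such that the following holds for $0\le p\le a$. Let $G\subseteq S\setminus K$ be a set in which no two names have the same first $p$ bits. Then there is $P\subseteq G\cap J$ with
\[
|(G\cap J)\setminus P|\le c(p+1)|G|/R\qquad\text{and}\qquad D_{2p+1}(P\mid G\setminus J)\le9R|G| .
\]
\end{lemma}
\begin{proof}
We use induction on $p$. For $p=0$ we have $|G|\le1$, and the only nontrivial case is $G=\{u\}$ with $u$ fresh. By freshness and the bounds~\eqref{e:closed} on (L0) and on (L1) at time $0$, we have $D_0(\{u\}\mid\emptyset)\le3R$. Lemma~\ref{l:step} gives the claim.

Let $p\ge1$ and $g=|G|$. Split $G$ into $G_0$ and $G_1$ according to the $p$-th bit of the names, and put $T_e=G_e\setminus J$ for $e\in\{0,1\}$. Within each $G_e$ the first $p-1$ bits are distinct. So the induction hypothesis gives sets $P_e\subseteq G_e\cap J$ with $D_{2p-1}(P_e\mid T_e)\le9Rg$.

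At time $2p-1$ the messages of $G_0$ are short. Revealing them costs at most $gR^2+O(g\log n)$ bits, so
\[
D_{2p-1}(P_1\mid T_1\cup G_0)\le2R^2g .
\]
The messages of $P_1$ are long. Apply Lemma~\ref{l:step} to $(P_1,T_1\cup G_0)$ with $\ell=R^3$, and to $(P_0,T_0)$ with $\ell=R^2$. Each application loses $O(g/R)$ threads, and we get
\[
D_{2p}(P_1'\mid T_1\cup G_0)\le4Rg,\qquad D_{2p}(P_0'\mid T_0)\le4Rg .
\]

At time $2p$ the messages of $G_1$ are short and those of $G_0$ are long. So $D_{2p}(P_0'\mid T_0\cup G_1)\le2R^2g$. Apply Lemma~\ref{l:step} to $(P_0',T_0\cup G_1)$ with $\ell=R^3$, and to $(P_1',T_1\cup G_0)$ with $\ell=R^2$. We lose another $O(g/R)$ threads and get
\[
D_{2p+1}(P_0''\mid T_0\cup G_1)\le4Rg,\qquad D_{2p+1}(P_1''\mid T_1\cup G_0)\le4Rg .
\]

Let $P=P_0''\cup P_1''$ and $T=T_0\cup T_1=G\setminus J$. We have $T\subseteq T_0\cup G_1$ and $T\cup P_0''\subseteq T_1\cup G_0$. The chain rule therefore gives
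\[
D_{2p+1}(P\mid T)\le8Rg+O(g\log n)\le9Rg .
\]
The number of threads lost is at most $cp(|G_0|+|G_1|)/R+O(g/R)$, where the constant in $O(\cdot)$ does not depend on $c$ or $p$. This is at most $c(p+1)g/R$ if $c$ is large enough.\qed
\end{proof}

\begin{lemma}\label{l:final}
If $(x,y)$ is typical and $\cS$ is not fragile for $x$, then $|J|>r/10$ and
\begin{equation}\label{e:final}
C(U_J\mid U_{S\setminus J},\tau)\ge\tfrac34|J|R^3,\qquad C(V_J\mid V_{S\setminus J},\tau)\ge\tfrac34|J|R^3 .
\end{equation}
\end{lemma}
\begin{proof}
The bound on $|J|$ follows from Lemma~\ref{l:K} and the definition of fragility. Apply Lemma~\ref{l:induct} with $p=a$ and $G=S\setminus K$, and put $T=G\setminus J$, so that $T\cup K=S\setminus J$. We get $P\subseteq J$ with $D_{H-1}(P\mid T)\le9R|S|$.

Lemma~\ref{l:step} at time $H-1$ gives~\eqref{e:step} for the strings $U_u$, on some set $P_U\subseteq P$. Applying it at time $H-1$ to the messages $M_u^H$, and then at time $H$, gives~\eqref{e:step} for the strings $V_u$, on some set $P_V\subseteq P$. Each of $P_U$ and $P_V$ misses $O(a|S|/R)$ threads of $J$.

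To put the whole record $\tau$ in the condition of~\eqref{e:step}, we need add only the short messages of the last two times. This costs $O(|S|R^2)$ bits. Hence both complexities in~\eqref{e:final} are at least $|J|R^3-O(a|S|R^2)$. Since $a|S|=O(rR/\log^3n)$ and $|J|>r/10$, the lemma follows.\qed
\end{proof}

\subsection{The bias of a product of signs}\label{s:bias}

\begin{proof}[of Proposition~\ref{p:bias}]
Fix $\cS$. The pairs with a given record $\tau$ form a rectangle $A_\tau\times B_\tau$, where $A_\tau$ and $B_\tau$ are the sets of inputs in $A$ and $B$ consistent with $\tau$. Once $\tau$ is fixed, each leak depends on at most one of $x$ and $y$. So the pairs with a given record and a given run also form a rectangle. The record and the run determine $K$ and $J$. There are $2^{O(|S|\log n)}$ possible runs.

Fix a record and a run with $|J|>r/10$, and fix values of $U_{S\setminus J}$ and $V_{S\setminus J}$. Let $\mu_A$ be the fraction of $x\in A$ that lie in $A_\tau$ and have this value of $U_{S\setminus J}$. Define $\mu_B$ similarly. The pairs that have this record, this run and these values, and that satisfy~\eqref{e:final}, form a rectangle $A'\times B'$. On it, $Z_\cS$ is a constant sign times $(-1)^{\langle U_J,V_J\rangle}$.

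Let $f(U)$ be the fraction of $x\in A$ that lie in $A'$ and have $U_J=U$. Define $f'(V)$ similarly from $B'$. At most $2^t$ values of $U_J$ are taken by a $2^{-t}$ fraction or more of the strings counted by $\mu_A$, and these values can be listed from $\tau$, $U_{S\setminus J}$ and $t$. By~\eqref{e:final}, therefore,
\[
f(U)\le2^{-\frac34|J|R^3+O(\log n)}\mu_A\quad\text{for all }U.
\]
Also $\sum_Uf(U)\le\mu_A$, and the same bounds hold for $f'$ with $\mu_B$. The matrix $((-1)^{\langle U,V\rangle})$ has operator norm $2^{|J|R^3/2}$, as in~\cite{CG}. So the contribution of $A'\times B'$ to $\Ex\, Z_\cS$ has absolute value at most
\[
2^{|J|R^3/2}\,\|f\|_2\,\|f'\|_2\le2^{-|J|R^3/4+O(\log n)}\mu_A\mu_B .
\]
Sum over the fixed values, then over the runs, then over the records. All these rectangles together contribute at most
\[
2^{-rR^3/40+O(|S|\log n)}\le Q^{-62r}.
\]

The rectangles are disjoint. By Lemma~\ref{l:final}, they contain every typical pair for which $\cS$ is not fragile. Hence
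\[
|\Ex\, Z_\cS|\le3Q^{-62r}+\prob[\,C(x)\ge0.9k\text{ and $\cS$ is fragile for }x\,].
\]
There are at most $Q^{61r}$ sets $\cS$. Summing over them and using Lemma~\ref{l:fragile} gives at most $1+Q^{17r}\le Q^{18r}$.\qed
\end{proof}

\subsection{From signs to colors}

For $f:\{-1,1\}^L\to\mathbb R$, write $f(\xi)=\sum_{Y\subseteq[L]}\hat f(Y)\prod_{i\in Y}\xi_i$. Expectations and norms of such functions refer to the uniform distribution.

\begin{lemma}\label{l:poly}
For $0<\gamma\le1/3$ there is a polynomial $f$ on $\{-1,1\}^L$, of degree at most $q=O(\gamma^{-2}\log^2(1/\gamma))$, such that
\begin{itemize}
\item[(a)] $f\ge0$ everywhere, and $f(\xi)\ge1$ when $\sum_i\xi_i>0$;
\item[(b)] $\Ex f\le(1+\gamma)/2$;
\item[(c)] $|\hat f(Y)|\le(8q/\sqrt L)^{|Y|}\,\Ex f$ for all $Y$.
\end{itemize}
\end{lemma}
\begin{proof}
By Diakonikolas et al.~\cite[Theorem~1.2 and Lemma~3.4]{DGJSV}, for every halfspace $\chi:\{-1,1\}^L\to\{-1,1\}$ there is a polynomial $\phi\ge\chi$ of degree at most $q$ with $\Ex(\phi-\chi)\le\gamma$. Take $\chi$ to be majority, which has mean $0$ because $L$ is odd. Let $f$ be the average of $(1+\phi)/2$ over all permutations of the variables. This gives (a) and (b).

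For (c) we use two consequences of hypercontractivity~\cite[Theorems~9.21 and~9.22]{OD}. A polynomial $\psi$ of degree $j$ satisfies $\|\psi\|_t\le(t-1)^{j/2}\|\psi\|_2$ for $t\ge2$, and $\|\psi\|_2\le e^j\|\psi\|_1$. By interpolation of norms and $f\ge0$,
\[
\|f\|_{1+1/q}\le\|f\|_1^{1-2/(q+1)}\|f\|_2^{2/(q+1)}\le e^2\,\Ex f .
\]
Let $|Y|=j$ with $1\le j\le q$, and let $\psi_j$ be the $j$-th elementary symmetric polynomial. Since $f$ is symmetric, H\"older's inequality gives
\[
\binom Lj|\hat f(Y)|=|\Ex(f\psi_j)|\le\|f\|_{1+1/q}\|\psi_j\|_{q+1}\le e^2q^{j/2}\binom Lj^{1/2}\Ex f .
\]
Now use $\binom Lj\ge(L/q)^j$ and $e^2<8$.\qed
\end{proof}

\begin{proof}[of Theorem~\ref{t:table}]
We may assume $k\le n$, and so $\eta\ge n^{-1/2}$. Take $f$ from Lemma~\ref{l:poly} with $\gamma=\eta/3$. Then $q=O(\eta^{-2}\log^2n)$. Since $R=(\log n)^{O(1)}$, a large enough $c_1$ ensures $dq\le k/R^5$. In particular $q\le n$, and $8q/\sqrt L\le Q^{-28}$.

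Let $\varepsilon_b=1$ if the $b$-th bit of $z$ is $1$, and $\varepsilon_b=-1$ otherwise. By (a), the indicator of the event $W_d(x,y)=z$ is at most
\[
\prod_{b=1}^df(\varepsilon_bZ_{b,1},\ldots,\varepsilon_bZ_{b,L}).
\]
This is a polynomial of degree at most $dq$ in the signs. By (c), the coefficient of $Z_\cS$ in it has absolute value at most $Q^{-28|\cS|}(\Ex f)^d$. Proposition~\ref{p:bias} and (b) give
\begin{align*}
\prob[W_d(x,y)=z]&\le(\Ex f)^d\Bigl(1+\sum_{r\ge1}Q^{-28r}Q^{18r}\Bigr)\\
&\le2^{-d}(1+\eta/3)^{d+1}\le2^{-d}(1+\eta)^d .
\end{align*}
\qed
\end{proof}

\section{Kolmogorov complexity extraction}

We first lengthen the output. At the same time we make the table balanced in almost every single column and line. This is the role that rainbow balancing plays in~\cite{Zim}.

\begin{theorem}\label{t:long}
There is a constant $c_2$ with the following property. Let $0<\eta\le1$, let $\epsilon\le1/2$ be a power of $2$, let $k\le n$, and let
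\[
1\le m\le k-\eta^{-2}\log(1/\epsilon)\log^{c_2}n .
\]
There is a function $E:\zon\times\zon\to\zo^m$, computable in polynomial time given $k$, $m$ and $\epsilon$, such that the following holds for every $A\subseteq\zon$ with $|A|\ge2^k$. For all but $\epsilon2^k$ strings $y\in\zon$, and for every $T\subseteq\zo^m$,
\[
\prob_{x\in A}[E(x,y)\in T]\le\epsilon^{-\eta}\bigl(|T|/2^m+2\epsilon\bigr).
\]
The same holds with the roles of $x$ and $y$ exchanged.
\end{theorem}
\begin{proof}
Let $\Ext$ be the strong $(k,\epsilon)$-extractor of~\eqref{e:iter}, with its output cut to $m$ bits, and let $d$ be its seed length. Define
\[
E(x,y)=\Ext(x,W_d(x,y))\oplus\Ext(y,W_d(x,y)).
\]
Choose $\eta'=\Theta(\eta/\log^2n)$ so that $\rho=(1+\eta')^d\le\epsilon^{-\eta}$, and put $k_0=\lceil d\,\eta'^{-2}\log^{c_1}n\rceil$. If $c_2$ is large enough, then $2^{d+m+k_0}\le\epsilon2^k$.

For $\sigma\in\zo^d$ and $v\in\zo^m$, let $A_{\sigma,v}=\{x\in A\mid\Ext(x,\sigma)=v\}$. Call this class \emph{large} if it has at least $2^{k_0}$ elements. At most an $\epsilon$ fraction of $A$ lies in some class that is not large.

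By Theorem~\ref{t:table}, for each large class fewer than $2^{k_0}$ strings $y$ satisfy
\[
\prob_{x\in A_{\sigma,v}}[W_d(x,y)=\sigma]>\rho\,2^{-d}.
\]
Discard these strings for all large classes. At most $\epsilon2^k$ strings are discarded. For any other $y$, summing over the classes with $v\oplus\Ext(y,\sigma)\in T$ gives
\begin{align*}
\prob_{x\in A}[E(x,y)\in T]&\le\epsilon+\rho\cdot\prob_{x\in A,\,\sigma}[\Ext(x,\sigma)\oplus\Ext(y,\sigma)\in T]\\
&\le\epsilon+\rho\,(|T|/2^m+\epsilon).
\end{align*}
Here $\sigma$ is uniform, and the last step holds because $\Ext$ is strong. The statement of Theorem~\ref{t:table} is symmetric in $A$ and $B$, so the same argument works with $x$ and $y$ exchanged.\qed
\end{proof}

\begin{theorem}\label{t:kolm}
There is a constant $c_3$ with the following property. Let $s(n)\le n$, $\alpha(n)$ and $m(n)$ be natural numbers, and let $\eta(n)\in(0,1]$ be rational, all computable in time polynomial in $n$. Suppose that
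\[
m(n)\le s(n)-\eta(n)^{-2}(\alpha(n)+1)\log^{c_3}n .
\]
Then there is a polynomial-time function $E:\zon\times\zon\to\zo^{m(n)}$ such that, for all $x,y\in\zon$, if
\begin{itemize}
\item[(i)] $C(x)\ge s(n)$ and $C(y)\ge s(n)$, and
\item[(ii)] $\dep(x,y)\le\alpha(n)$,
\end{itemize}
then
\begin{itemize}
\item[(1)] $C(E(x,y)\mid x)\ge m(n)-(1+\eta(n))\alpha(n)-O(1)$, and
\item[(2)] $C(E(x,y)\mid y)\ge m(n)-(1+\eta(n))\alpha(n)-O(1)$.
\end{itemize}
\end{theorem}
\begin{proof}
We drop the argument $n$. Let $\beta$ be an integer constant, to be chosen below. Put
\[
t=\lceil(1+\eta)\alpha\rceil+2\beta,\qquad\epsilon=2^{-t},\qquad k=s-\lceil\log^2n\rceil .
\]
Take $E$ from Theorem~\ref{t:long}, with $\eta/2$ in place of $\eta$. Its hypothesis holds for large $n$ if $c_3=c_2+3$. Since $(1+\eta)(1-\eta/2)\ge1$, we have $\epsilon^{1-\eta/2}\le2^{-\alpha-\beta}$.

We prove (2), the proof of (1) being symmetric. For $v\in\zon$, let $T_v=\{z\in\zo^m\mid C(z\mid v)<m-t\}$. This set has density at most $\epsilon$. Suppose that $E(x,y)\in T_y$.

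Let $\kappa=C(x)$ and $A_0=\{u\in\zon\mid C(u)\le\kappa\}$. Choose $A\supseteq A_0$ with $2^k\le|A|\le2^{\kappa+1}$. Call a column $v$ \emph{bad} if more than $2^{\kappa-\alpha-\beta+3}$ strings $u\in A_0$ have $E(u,v)\in T_v$. If $v$ is not one of the exceptions in Theorem~\ref{t:long}, the number of such strings is at most
\[
2^{\kappa+1}\cdot3\epsilon^{1-\eta/2}<2^{\kappa-\alpha-\beta+3}.
\]
So there are at most $2^k$ bad columns. They can be enumerated from $O(\log n)$ bits, and hence have complexity at most $k+O(\log n)<s$. Thus $y$ is not bad.

Given $y$, the string $x$ is described by $\beta$ and by its rank in an enumeration of $\{u\in A_0\mid E(u,y)\in T_y\}$. Write the rank with exactly $\kappa-\alpha-\beta+3$ bits. Then $\kappa$ can be recovered from the length of the description, since $n=|y|$ determines $\alpha$. Hence
\[
C(x\mid y)\le C(x)-\alpha-\beta+O(\log\beta),
\]
where the constant in $O(\cdot)$ does not depend on $\beta$. For large enough $\beta$ this contradicts (ii). So $C(E(x,y)\mid y)\ge m-t$.\qed
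\end{proof}

Taking $\eta\approx1/\log n$ gives the first part of Result~1. Taking $\eta=1/(\alpha+1)$ gives deficiency $\alpha+O(1)$ with $s-(\alpha+1)^3\log^{c_3}n$ output bits, which is the second part.

\section{Extraction from distributions}

\begin{theorem}\label{t:dist}
There is a constant $c_4$ such that the following polynomial-time functions exist, for all $k\le n$, $0<\epsilon\le1/2$ and $0<\eta\le1$.
\begin{itemize}
\item[(a)] For $1\le m\le k-\eta^{-2}\log(1/\epsilon)\log^{c_4}n$, a function $E:(\zon)^2\to\zo^m$ such that, for all independent $(n,k)$-sources $X$ and $Y$, the output $E(X,Y)$ is $\epsilon$-close to a distribution with min-entropy at least $m-\eta\log(1/\epsilon)$. This remains true, on average, given the value of either source.
\item[(b)] For $k\ge\log(1/\epsilon)\log^{c_4}n$, a function $E':(\zon)^3\to\zo^m$ with $m=k-O(\log(n/\epsilon))$ such that, for any three independent $(n,k)$-sources, the output is $\epsilon$-close to uniform.
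\end{itemize}
\end{theorem}
\begin{proof}
(a) Use Theorem~\ref{t:long} with $\eta/6$ in place of $\eta$, and with a power of two $\epsilon_0\in[\epsilon^6,\epsilon^5]$ in place of $\epsilon$. Put $\rho=\epsilon_0^{-\eta/6}\le\epsilon^{-\eta}$. By convexity we may assume that $X$ is uniform on a set $A$.

The value $y$ of $Y$ is exceptional with probability at most $\epsilon_0$. For any other $y$, let $T$ be the set of outputs whose probability exceeds $\rho2^{-m}$. Theorem~\ref{t:long} shows that their total excess probability is at most $2\rho\epsilon_0$. So $E(X,y)$ is $2\rho\epsilon_0$-close to a distribution with min-entropy at least $m-\log\rho$. The total error is at most $3\rho\epsilon_0\le3\epsilon^4\le\epsilon$. The argument given $X$ is symmetric.

(b) Let $\Ext$ be the strong $(k,\epsilon^2)$-extractor of~\eqref{e:iter}, with seed length $d$. Put
\[
E'(x_1,x_2,x_3)=\Ext(x_3,W_d(x_1,x_2)).
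\]
Choose $\eta'=\Theta(1/\log^2n)$ with $(1+\eta')^d\le1/\epsilon$. If $c_4$ is large enough, Theorem~\ref{t:table} applies with $\eta'$. It shows that no seed has probability more than $2^{-d}/\epsilon$. The seed is independent of the third source, so the error is at most $\epsilon^2/\epsilon=\epsilon$.\qed
\end{proof}

Theorem~\ref{t:table} has no additive error term, so it also applies directly to dependent distributions. Suppose that the probabilities of $(X,Y)$ are at most $2^\alpha$ times those of some pair of independent $(n,k)$-sources, where $k\ge d\,\eta^{-2}\log^{c_1}n$. Then $W_d(X,Y)$ has min-entropy at least $d-\alpha-2\eta d$. The loss of $\alpha$ cannot be avoided, by the argument for distributions in~\cite{Zim}.

\end{document}
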